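\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pole}{\operatorname{pole}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
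\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\usepackage{hyperref}

\begin{document}

\title{A linear bound for $p$-power torsion points on elliptic curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any prime. We show that an elliptic curve over a number field of degree $d$ can have a rational point of order $p^n$ only if $p^n\ll_p d$. This is best possible, and it replaces the exponential bound of Parent. It follows that for large $n$, the non-cuspidal points of least degree on $X_1(p^n)$ are CM points. The main step is a vanishing theorem for the Selmer groups of cyclotomic twists of newforms that is uniform in the level.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{Mer96}, Merel showed that the torsion of an elliptic curve over a number field $K$ is bounded in terms of $d=[K:\QQ]$. The explicit bounds of Oesterl\'e for points of prime order (see \cite{DKSS23}) and of Parent \cite{Par99} for points of order $p^n$ are exponential in $d$, the latter even when $p$ is fixed. A polynomial bound is conjectured, and curves with complex multiplication suggest that the truth is essentially linear \cite{HS99,CCS13}. Polynomial bounds have been obtained when the $j$-invariant is integral \cite{HS99} or otherwise restricted \cite{CP18,BG24}. Derickx and Stoll \cite{DS25} deduced a linear bound for points of prime order from conjectures on the analytic ranks of newforms.

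In this article we settle the question for points of $p$-power order, for each fixed prime $p$. We show that if an elliptic curve $E/K$ has a $K$-rational point of order $p^n$, then
\[
[K:\QQ]\ \ge\ c_p\,p^n\,[\QQ(j(E)):\QQ]^{1/11},
\]
where $c_p>0$ depends only on $p$ (Theorem~\ref{thm:main}). There is no hypothesis on $p$, $E$ or $K$. The least degree of a non-cuspidal point of $X_1(p^n)$ therefore has order of magnitude $p^n$, and for large $n$ it is attained only at CM points (Corollary~\ref{cor:least}). The constant $c_p$ is not effective.

Our main arithmetic input is a uniform version of a theorem of Kato \cite{Kat04} and Rohrlich \cite{Roh88}. They proved that the Selmer group of a fixed newform $g$, twisted by a character $\chi$ of $p$-power conductor, vanishes for almost all $\chi$. We prove in Theorem~\ref{thm:selmer} that when the level of $g$ and the conductor of its nebentypus both equal $p^a$, it vanishes as soon as $\chi$ has conductor at least $p^{a+c}$, with $c$ independent of $a$ and $g$. To do so, we place a sequence of counterexamples in one family of Galois representations. The Bloch--Kato conditions at $\chi$ and at $\chi\xi$, for $\xi$ of small conductor, are exchanged by an operator that is defined over the whole family. This produces a single non-zero Laurent series that has too many zeros.

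The operator in question is due to Colmez \cite{Col10}, and we rely on the reciprocity law of Cherbonnier and Colmez \cite{CC99}. We also need to bound the $p$-adic Hecke field of $g$, which we do by the method of Liu, Wan and Xiao \cite{LWX17}.

We pass from Selmer groups to points of low degree by comparing a principal divisor with the gonality bound of Abramovich \cite{Abr96}. Here we follow the strategy of \cite[Proposition 7.1]{DKSS23} and \cite[\S\S2--4]{DS25}, but we work on $X(p^n)$ over $\QQ(\mu_{p^\infty})$ (Theorem~\ref{thm:low}). An analysis of the Lie algebra of the $p$-adic Galois image of $E$ then completes the proof.

\section{Set up}
Fix a prime $p$ and embeddings of $\overline{\QQ}$ into $\mathbb{C}$ and $\overline{\QQ}_p$. Let $v$ be the valuation with $v(p)=1$. Put $q=p$ if $p$ is odd and $q=4$ if $p=2$. Let $\cK=\QQ(\mu_{p^\infty})$. The cyclotomic character $\chi_\cyc$, whose Hodge--Tate weight is $1$, identifies $\Gal(\cK/\QQ)$ with $\Zp^\times=\Delta\times\Gamma$, where $\Gamma=1+q\Zp$. We write $\sigma_u$ for the element corresponding to $u\in\Zp^\times$, and fix a compatible system $(\zeta_n)$ of primitive $p^n$-th roots of unity. For a finite extension $L/\Qp$, we write $e_L$ for its ramification index.

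\subsection{Newforms with primitive nebentypus}
\begin{defn}
For $a\ge4$, let $\cF_a$ be the set of newforms of weight $2$ and level $p^a$ whose nebentypus has conductor $p^a$. For $g\in\cF_a$, let $L_g/\Qp$ be the field generated by its Fourier coefficients, and let $V_g$ be the associated two-dimensional Galois representation over $L_g$, with Hodge--Tate weights $0$ and $1$.
\end{defn}

The Weil--Deligne representation of $V_g$ at $p$ is a sum of two characters whose ratio is ramified. If $v(a_p(g))\in\{0,1\}$, we call $g$ ordinary. In that case $V_g|_{G_{\Qp}}$ has a one-dimensional quotient of Hodge--Tate weight $0$. Otherwise $0<v(a_p(g))<1$. As $V_g$ comes from an abelian variety, for every $\chi$ of finite order the subspace $H^1_f(\Qp,V_g\otimes\chi)$ is the kernel of the dual exponential map $\exp^*$ and has codimension one \cite[\S3]{BK90}.

\begin{theorem}[Kato, Rohrlich; see {\cite[Theorems 13.5 and 14.2]{Kat04}}]\label{thm:KR}
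For a fixed $g$, we have $H^1_f(\QQ,V_g\otimes\chi)=0$ for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.
\end{theorem}

The next result belongs to the theory of the boundary of the eigencurve, due to Liu, Wan and Xiao \cite{LWX17} for definite quaternion algebras and to Diao and Yao \cite{DY23} for $\GL_2$. We deduce what we need from the estimates of \cite{LWX17}, following the argument given there.

\begin{proposition}\label{prop:field}
We have $[L_g:\Qp]\ll_p p^a$ for all $g\in\cF_a$.
\end{proposition}
\begin{proof}
Let $\varepsilon_g$ be the nebentypus. The conjugates of $g$ over $\Qp(\varepsilon_g)$ have the same nebentypus and the same slope. It therefore suffices to bound the multiplicity of a slope, independently of $a$ and $\varepsilon_g$.

Choose $N\in\{5,7\}$ prime to $p$. The group $\Pi=\Gamma_0(q)\cap\Gamma_1(N)$ is free, of rank $r$ say, so its augmentation ideal $I$ is a free $\ZZ[\Pi]$-module of rank $r$. The matrices $\delta_i=\sm pi01\sm10{Nqi}1$, for $0\le i<p$, represent $\Pi\sm p001\Pi/\Pi$. Define additive maps $f_i:\ZZ[\Pi]\to\ZZ[\Pi]$ by $\delta_i^{-1}\gamma=f_i(\gamma)\delta_{i'}^{-1}$. For a continuous character $\nu$ of $\Zp^\times$, let $C_\nu$ be the space of continuous functions on $\Zp$ with the right action
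\[
\left(h\big|\sm abcd\right)(z)=\nu(cz+d)\,h\!\left(\frac{az+b}{cz+d}\right).
\]
The formula $U(h\otimes x)=\sum_i h|\delta_i\otimes f_i(x)$ defines compatible operators on $C_\nu\otimes_{\ZZ[\Pi]}I\cong C_\nu^{\,r}$ and on $C_\nu\otimes_{\ZZ[\Pi]}\ZZ[\Pi]=C_\nu$.

The entries of $U$ on $C_\nu^{\,r}$ are integral combinations of matrices in $\sm{p\Zp}{\Zp}{q\Zp}{\Zp^\times}$. For any operator of this shape, \cite[Propositions 2.17, 3.14 and Theorem 3.16]{LWX17} give the following. Fix $\nu|_\Delta$ and put $T=\nu(\exp q)-1$. The Fredholm determinant of $U$ on locally analytic vectors is $\sum c_n(T)X^n$, where
\[
c_n\in(p,T)^{\lambda(n)}\subset\Zp[[T]],\qquad \lambda(n)=\sum_{0\le i<n}\left(\lfloor i/r\rfloor-\lfloor i/pr\rfloor\right).
\]
For $0<v(T)<1$ we thus have $v(c_n(T))\ge\lambda(n)v(T)$. Equality holds if and only if the coefficient of $T^{\lambda(n)}$ in $c_n$ is a unit. We then call $n$ sharp; this does not depend on $T$.

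Now let $\nu(z)=z^{k-1}\varepsilon(z)$, with $k\ge1$ and $\varepsilon$ of conductor $p^m\ge q^2$. Let $M\subset C_\nu$ consist of the functions that are polynomial of degree $<k$ on each coset of $p^mq^{-1}\Zp$. There is a $U$-equivariant exact sequence
\[
0\longrightarrow H_1(\Pi,M)\longrightarrow M^r\longrightarrow M\longrightarrow0 .
\]
By Shapiro's lemma, the first term is the homology of $\Gamma_0(p^m)\cap\Gamma_1(N)$ in weight $k+1$ with primitive character $\varepsilon^{\pm1}$ at $p$, and $U$ acts on it as $U_p$. The cuspidal eigenvalues have complex absolute value $p^{k/2}$. Half of the Eisenstein eigenvalues have absolute value $1$ and half have absolute value $p^k$. So the determinants of $U$ on $H_1(\Pi,M)$ for $\varepsilon$ and for $\varepsilon^{-1}$, which are complex conjugate, have product $p^{k(r-1)\dim M}$.

Take $p^m=q^2$, so that $\dim M=qk$. The matrix $\delta_i$ sends the class of $z_0+(q/p)z_1$ modulo $q$ into the class of $i+pz_0$. Hence $U|_M$ consists of $q/p$ blocks indexed by $z_0$. Each block is the product of the Fourier matrix $\left(\varepsilon(1+Niz_1q^2/p)\right)_{z_1,i}\otimes\mathrm{Id}_k$ and the block diagonal matrix with entries $\varepsilon(1+Nqiz_0)\operatorname{Sym}^{k-1}\delta_i$. Therefore
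\[
v(\det U|_M)=\frac qp\left(\frac{pk}2+\frac{pk(k-1)}2\right)=\frac{qk^2}2 .
\]
It follows that the valuations of $\det U|_{M^r}$ for $\varepsilon$ and $\varepsilon^{-1}$ add up to $rqk^2$. Each is at least $\lambda(rqk)v(T)$, and this equals $rqk^2/2$ because $v(T)=1/(p-1)$ for odd $p$ and $v(T)=1/2$ for $p=2$. So the Newton polygon meets its lower bound at $n=rqk$.

The lower bound is convex, with sides of length at most $2r$. A side of the Newton polygon that meets it at an interior point is contained in it. Thus there is a sharp index within $2r$ of $rqk$, for every $k$ and every $\nu|_\Delta$. By the same observation, whenever $0<v(T)<1$, every side of the Newton polygon has length at most $(q+4)r$. We conclude by taking $\nu=\varepsilon_g^{\pm1}$.
\end{proof}

\subsection{Overconvergent $(\varphi,\Gamma)$-modules over a deformation ring}
Let $(A,\fm)$ be a complete noetherian local ring with finite residue field $\FF$ of characteristic $p$. Put $\cA=\varprojlim (A/\fm^n)((X))$, with the usual $A$-linear operators $\varphi$, $\psi$ and $\sigma_u$. For $b\ge1$, set
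\[
w_b\Big(\sum c_iX^i\Big)=\inf_i\left(i+b\operatorname{ord}_\fm c_i\right),\qquad \cA_b=\{f:w_b(f)>-\infty\},\qquad\cA^\dagger=\bigcup_b\cA_b .
\]
The ring $\cA_b$ is complete for $w_b$, and the series defining its elements converge for $w_{b'}$ when $b'>b$. If $f\in\cA^\dagger$, then $w_b(f)$ tends to the $X$-adic valuation of $f\bmod\fm$ as $b\to\infty$. In particular, $f$ is a unit of $\cA^\dagger$ if it is non-zero modulo $\fm$.

Let $\pole_nf\ge0$ be the order of the pole of $f\bmod\fm^{n+1}$. Then $f\in\cA^\dagger$ if and only if $\pole_nf=O(n+1)$. Since $\varphi(X)\equiv X^p\bmod pX$, we have
\begin{equation}\label{eq:poles}
\pole_n\sigma_uf=\pole_nf,\qquad \pole_n\varphi f\le p\pole_nf+pn,\qquad\pole_n\psi f\le p^{-1}\pole_nf+n+1 .
\end{equation}
By a point of $A$ we mean a local homomorphism $x:A\to\cO_L$, with $L/\Qp$ finite.

\begin{lemma}\label{lem:zeros}
Let $G\in\cA^\dagger$. There is a constant $B$ such that, for every point $x:A\to\cO_L$ with $x(G)\ne0$, the series $x(G)$ converges and has at most $B$ zeros on the annulus $0<v(X)\le1/(Be_L)$.
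\end{lemma}
\begin{proof}
Write $G=\sum c_iX^i\in\cA_b$. The ideal $J$ generated by the $c_i$ is generated by those with $|i|\le i_0$, for some $i_0$. Let $\mu$ be the least valuation of an element of $x(J)$. By the Artin--Rees lemma, there is a constant $b'$, independent of $x$, such that $v(x(c_{-i}))\ge\mu+(i/b-b')/e_L$ for $i>0$.

Suppose that $0<v(X)\le1/(2be_L)$. Some term of $x(G)$ has valuation at most $\mu+i_0v(X)$. The terms of index $>i_0$ have larger valuation. The term of index $-i$ has valuation at least $\mu+(i/2b-b')/e_L$, which is also larger once $i>i_1:=i_0+2bb'$. So there are at most $i_0+i_1$ zeros.
\end{proof}

Let $\rho:G_{\Qp}\to\GL_d(A)$ be continuous, and let $D$ be its \'etale $(\varphi,\Gamma)$-module. It is free of rank $d$ over $\cA$, and $D^{\psi=1}$ is the Iwasawa cohomology $H^1_{\mathrm{Iw}}(\Qp(\mu_{p^\infty}),\rho)$, compatibly with specialization \cite{Dee01,CC99}. We write $\cA^\dagger(\Gamma)$ for the ring obtained from $\cA^\dagger$ on replacing $X$ by $\gamma-1$, where $\gamma$ generates $\Gamma$. The following is a version for families of results of Cherbonnier and Colmez \cite{CC98,Col10}. For part (i), see also Bellovin \cite{Bel23}.

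\begin{proposition}\label{prop:oc}
\begin{enumerate}[(i)]
\item $D$ has a basis $(e_l)$ in which the matrix $P$ of $\varphi$ lies in $\GL_d(\cA^\dagger)$.
\item For such a basis and large $b$, the module $D_b=\bigoplus\cA_be_l$ is stable under $\Zp^\times$ and contains $D^{\psi=1}$.
\item Put $D^\dagger=\bigcup D_b$. Then $(D^\dagger)^{\psi=0,\Delta}$ is free of rank $d$ over $\cA^\dagger(\Gamma)$. The series defining the action converge for $w_b$, for all large $b$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first assume (i). The coordinates of $y\in D^{\psi=1}$ satisfy $y=\psi(P^{-1}y)$, and the matrix $Q$ of $\sigma_u$ satisfies $Q=\psi(P^{-1}Q\,\sigma_uP)$. In both cases, \eqref{eq:poles} gives $\pole_n\le p^{-1}\pole_n+O(n+1)$, uniformly in $y$ and $u$. This proves (ii).

Let $\gamma_k=\sigma_{1+p^k}$. Choose $k\ge2$ such that the matrix of $\gamma_k$ on $D/\fm D$ is congruent to $1$ modulo $X^2$. For large $b$, we then have
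\begin{equation}\label{eq:gammak}
w_b((\gamma_k-1)y)\ge w_b(y)+2\qquad(y\in D_b).
\end{equation}
Identify $D^\dagger$ with $(1+X)\varphi^k(D^\dagger)$ via $y\mapsto(1+X)\varphi^k(y)$. The operator $Y=\gamma_k-1$ on the latter becomes $X+(1+X)(\gamma_k-1)$. Hence $Y$ is invertible, and $Y^i=X^i(1+\epsilon_i)$ for all $i\in\ZZ$, where $\epsilon_i$ increases $w_b$ by at least $1$. The map $\sum c_{il}X^ie_l\mapsto\sum c_{il}Y^ie_l$ is therefore an isometric automorphism of $D_b$. So $(1+X)\varphi^k(D^\dagger)$ is free of rank $d$ over the ring $\cA^\dagger$ in the variable $Y$. Since $(D^\dagger)^{\psi=0}$ is the direct sum of the translates of this module under $(\ZZ/p^k)^\times$, we obtain (iii).

We now prove (i). Let $M=\End(D/\fm D)$, with a fixed basis over $\FF((X))$. The previous paragraph, applied with $A=\FF$, shows that $\gamma-1$ has an inverse on $M^{\psi=0}$ which increases pole orders by $O(1)$.

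Given $(\alpha,\beta)\in M^2$, put $o=(\gamma-1)\alpha-(\varphi-1)\beta$. We claim that after subtracting a pair $((\varphi-1)y,(\gamma-1)y)$, which does not change $o$, we have
\begin{equation}\label{eq:homotopy}
\pole\alpha\le\pole o+O(1),\qquad\pole\beta\le p^{-1}\pole o+O(1).
\end{equation}
Take $y=\psi\alpha+\dots+\psi^m\alpha$, with $m$ so large that $\pole\psi^m\alpha=O(1)$. This replaces $\alpha$ by $\alpha_0+\psi^m\alpha$, where $\psi\alpha_0=0$. Applying $\psi$ to the definition of $o$ gives $\pole(\beta-\psi\beta)\le p^{-1}\pole o+O(1)$, and the bound for $\beta$ follows. Then $\pole((\gamma-1)\alpha_0)\le\pole o+O(1)$, and the bound for $\alpha$ follows.

Fix lifts $P_0$ and $Q_0$, with entries in $A[[X]][1/X]$, of the matrices of $\varphi$ and $\gamma$ on $D/\fm D$. Let $\mu$ be a large integer. Suppose that in some basis, the matrices of $\varphi$ and $\gamma$ are congruent modulo $\fm^n$ to $P'=\sum_{i<n}P_i$ and $Q'=\sum_{i<n}Q_i$, where for $i\ge1$
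\[
P_i\in X^{-p\mu(2i-1)}M_d(\fm^i[[X]]),\qquad Q_i\in X^{-\mu(2i-1)}M_d(\fm^i[[X]]).
\]
Expanding and using \eqref{eq:poles}, we find that
\[
\pole_n\left(P'\varphi(Q')-Q'\gamma(P')\right)\le p\mu(2n-2)+O(1),
\]
where the constant is independent of $n$ and $\mu$. Let $\varphi'$ and $\gamma'$ be the semilinear operators with matrices $P'$ and $Q'$. Modulo $\fm^{n+1}$, write $\varphi=(1+\alpha)\varphi'$ and $\gamma=(1+\beta)\gamma'$, with $\alpha,\beta\in M\otimes_\FF\fm^n/\fm^{n+1}$. Since $\varphi$ and $\gamma$ commute, we have $\varphi'\gamma'=(1+o)\gamma'\varphi'$. Hence $\pole o\le p\mu(2n-2)+O(1)$.

A change of basis that is trivial modulo $\fm^n$ alters $(\alpha,\beta)$ by an arbitrary pair $((\varphi-1)y,(\gamma-1)y)$. If $\mu$ was chosen large enough, \eqref{eq:homotopy} therefore provides $P_n$ and $Q_n$ of the required form. We obtain (i) on passing to the limit.
\end{proof}

\subsection{Dual exponential maps and twists}
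Let $\alpha$ be a function on $(\ZZ/p^m)^\times$. Following Colmez \cite{Col10}, define $m_\alpha$ on $D^{\psi=0}$ to be multiplication by $\alpha(i)$ on the summand $(1+X)^i\varphi^m(D)$, extending scalars if necessary. This operator preserves $(D^\dagger)^{\psi=0}$, and it commutes with $\Delta$ if $\alpha$ is $\Delta$-invariant. For a character $\xi$, we have
\begin{equation}\label{eq:commute}
m_\xi\,\sigma_u=\xi(u)\,\sigma_u\,m_\xi .
\end{equation}

Let $x:A\to\cO_L$ be a point such that the specialization $V_x$ of $\rho$ is de Rham with Hodge--Tate weights in $\{0,1\}$, the weight $0$ having multiplicity one. For $z\in D^{\psi=1}$ and $\chi$ of finite order, let $z_{x,\chi}\in H^1(\Qp,V_x\otimes\chi^{-1})$ denote the specialization of $z$.

\begin{lemma}\label{lem:ell}
Fix $m$ and a sufficiently large $b$. There is a constant $C$, independent of $x$, with the following property. For every character $\chi$ of $\Gamma$ of conductor $p^j\ge Ce_L$, there is an $A$-linear map $\ell_\chi$ from $D_b$ to a line over $\overline{\QQ}_p$ (on which $A$ acts through $x$) such that:
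\begin{enumerate}[(i)]
\item $\ell_\chi$ is continuous for $w_b$, and $\ell_\chi\circ\sigma_u=\chi(u)\ell_\chi$;
\item $\ell_\chi$ is non-zero on $D_b^{\psi=0,\Delta}$;
\item for $z\in D^{\psi=1}$, we have $\ell_\chi((1-\varphi)z)=0$ if and only if $\exp^*(z_{x,\chi})=0$;
\item for $y\in D_b^{\psi=0}$ and a character $\xi$ of $\Gamma$ of conductor dividing $p^m$, we have $\ell_\chi(m_\xi y)=0$ if and only if $\ell_{\chi\xi}(y)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $j_0$ be the least positive integer with $b\,v(\zeta_{j_0}-1)<1/e_L$, so that $p^{j_0}\ll_b e_L$. For $j\ge j_0$, applying $x$ and evaluating at $X=\zeta_j-1$ gives a continuous map
\[
D_b\longrightarrow S_j:=(L\otimes\Qp(\zeta_j))^d .
\]
It is equivariant for a semilinear action of $\Zp^\times$ on $S_j$, and $\varphi$ identifies $S_j\otimes_{\Qp(\zeta_j)}\Qp(\zeta_{j+1})$ with $S_{j+1}$. The union of the $S_j$ is the Sen module of $V_x$. Let $S_j^0$ be the direct summand of $S_j$ of weight $0$. It is free of rank one over $L\otimes\Qp(\zeta_j)$.

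Put $r=j_0+2$. Expand $\gamma_k^{p^r}-1$ in powers of $\gamma_k-1$. By \eqref{eq:gammak}, its matrix on $S_{j_0}$ has valuation at least
\[
\min_{i\ge1}\left(v\!\left(\binom{p^r}{i}\right)+2i\,v(\zeta_{j_0}-1)\right)\ge2 .
\]
The element $\gamma_k^{p^r}$ has finite order on $S_{j_0}^0$, so it acts trivially there. Consequently, for $j\ge j_0+k+2$, the action on $S_j^0$ factors through $(\ZZ/p^j)^\times$, and it is the regular representation by Hilbert 90.

Suppose that $j\ge j_0+k+m+3$. Define $\ell_\chi$ by projecting to the $\chi$-isotypic line of $S_j^0\otimes_L\overline{\QQ}_p$. Then (i) holds. The image of $\varphi$ is mapped into $S_{j-1}$, so $\ell_\chi$ vanishes on it. As the elements $(1+X)^i\varphi(e_l)$ span $S_j$, we obtain (ii).

For large $j$, the reciprocity law \cite[Th\'eor\`eme IV.2.1]{CC99} says that the image of $p^{-j}z$ in
\[
S_j^0=\Qp(\zeta_j)\otimes\mathrm{Fil}^0D_{\mathrm{dR}}(V_x)
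\]
is the dual exponential of the image of $z$ in $H^1(\Qp(\zeta_j),V_x)$. Both sides are compatible with traces, the first because $\psi z=z$. So the identity holds for our $j$ as well, which gives (iii).

Finally, $m_\xi$ descends to the automorphism of $\bigoplus_{i\in(\ZZ/p^m)^\times}\zeta_j^i\,S^0_{j-m}$ that multiplies the $i$-th summand by $\xi(i)$. By \eqref{eq:commute}, it carries the $\chi\xi$-isotypic part to the $\chi$-isotypic part. This gives (iv).
\end{proof}

\section{Uniform vanishing of the Selmer groups of cyclotomic twists}

\begin{theorem}\label{thm:selmer}
There is an integer $c\ge1$, depending only on $p$, such that $H^1_f(\QQ,V_g\otimes\chi)=0$ for every $a\ge4$, every $g\in\cF_a$ and every Dirichlet character $\chi$ of conductor $p^j$ with $j\ge a+c$.
\end{theorem}

We begin with a statement about a single form, for which we take $A=\cO_{L_g}$.

\begin{lemma}\label{lem:indep}
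Let $g\in\cF_a$ be non-ordinary, and let $D$ be attached to a lattice in $V_g$. Suppose that $z\in D^{\psi=1,\Delta}$ satisfies $\exp^*(z_\chi)\ne0$ for all but finitely many finite order characters $\chi$ of $\Gamma$. Put $y=(1-\varphi)z$. Then there is a finite order character $\xi$ of $\Gamma$ such that $y$ and $m_\xi y$ are linearly independent over $\cA^\dagger(\Gamma)$, with scalars extended to $L_g(\xi)$.
\end{lemma}
\begin{proof}
We extend scalars freely. Let $\cR$ be the Robba ring, and let $\cR^+$ be its subring of power series. By \cite{Ber08}, $D^\dagger$ embeds in $\cR\epsilon_1\oplus\cR\epsilon_2$, where $\varphi\epsilon_i=\delta_i(p)\epsilon_i$ and $\sigma_u\epsilon_i=\delta_i(u)\epsilon_i$. Here $\delta_1$ and $\delta_2$ are smooth characters of $\Qp^\times$ of conductor dividing $p^a$, their ratio is ramified, and $v(\delta_i(p))\notin\ZZ$.

For large $j$, evaluation at $\zeta_j-1$ maps $S_j^0$ isomorphically onto the line given by the Hodge filtration, and kills the summand of weight $1$. By weak admissibility, this line is not a Frobenius eigenline. It is therefore generated by a $\Zp^\times$-invariant vector whose two coordinates are non-zero multiples of Gauss sums.

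Write $z=z_1\epsilon_1+z_2\epsilon_2$, so that $\psi z_i=\delta_i(p)z_i$. The quotient $\cR/\cR^+$ is the space of locally analytic functions on $\Zp$, with $\psi$ acting by $h(t)\mapsto h(pt)$. The non-zero eigenvalues of this operator are powers of $p$, so $z_i\in\cR^+$. Hence
\[
y=\lambda_1\cdot(1+X)\epsilon_1+\lambda_2\cdot(1+X)\epsilon_2
\]
for distributions $\lambda_i$ on $\Zp^\times$. The element $m_\xi y$ is obtained on replacing $\lambda_i$ by $\xi\lambda_i$.

Suppose that the lemma fails. Each $(\cR\epsilon_i)^{\psi=0,\Delta}$ is a torsion-free topological module over the Robba ring of $\Gamma$ \cite[Theorem 3.1.1]{KPX14}. So a linear relation between $y$ and $m_\xi y$ gives
\begin{equation}\label{eq:ratio}
\lambda_1(\chi)\lambda_2(\chi\xi)=\lambda_2(\chi)\lambda_1(\chi\xi)
\end{equation}
for $\chi$ in an annulus of the character disc of $\Gamma$. By analytic continuation, \eqref{eq:ratio} holds for all $\chi$, and this is so for every $\xi$.

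On the other hand, let $\chi$ have a large conductor $p^j$, and write $\tau(\theta)=\sum_{u\in(\ZZ/p^j)^\times}\theta(u)\zeta_j^u$. The $\chi$-isotypic component of $y(\zeta_j-1)$ lies on the Hodge line, and it is non-zero by Lemma~\ref{lem:ell}(iii). Thus
\[
\lambda_1(\chi)\,\tau(\chi^{-1}\delta_1)=c_j\,\lambda_2(\chi)\,\tau(\chi^{-1}\delta_2)\ne0,
\]
where $c_j$ depends only on $j$. By \eqref{eq:ratio}, the quotient $\tau(\chi^{-1}\delta_1)/\tau(\chi^{-1}\delta_2)$ is the same for all $\chi$ of conductor $p^j$.

For $j\ge2a$, this quotient equals $(\delta_1/\delta_2)(u_\chi)$, where $u_\chi$ is defined by $\chi(1+p^{j-a}t)=\zeta_a^{u_\chi t}$. As $\chi$ varies, $u_\chi$ takes every value in $(\ZZ/p^a)^\times$. This contradicts the fact that $\delta_1/\delta_2$ is ramified.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:selmer}]
Suppose that there are forms $g_i\in\cF_{a_i}$ and characters of conductor $p^{j_i}$, with $j_i-a_i\to\infty$, whose Selmer groups are non-zero. We may assume that these characters all have the same restriction $\omega$ to $\Delta$. Put $V_i=V_{g_i}\otimes\omega$. Then $H^1_f(\QQ,V_i\otimes\chi_i^{-1})\ne0$ for a character $\chi_i$ of $\Gamma$ of conductor $p^{j_i}$. Lemma~\ref{lem:indep} holds for $V_i$, with the same proof. We may also assume that the $g_i$ are all ordinary or all non-ordinary.

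We first construct a family. By the proof of Proposition~\ref{prop:field}, the residue degrees of the $L_{g_i}$ are bounded. After unramified extensions of bounded degree, we obtain coefficient fields $L_i$ with a common residue field $\FF$ and with $[L_i:\Qp]\ll p^{a_i}$. Let $G_S$ be the Galois group of the maximal extension of $\QQ$ unramified outside $p\infty$. Choose a basis of a $G_S$-stable lattice in $V_i$. In the ordinary case, choose it so that $G_{\Qp}$ acts by upper triangular matrices, with quotient of weight $0$.

There are only finitely many homomorphisms $G_S\to\GL_2(\FF)$. After passing to a subsequence, the $V_i$ therefore come from points $x_i$ of a single universal lifting ring, which is noetherian. Choose an ideal that is maximal among those killed by infinitely many $x_i$, and discard the other points. The quotient $A$ is a domain carrying a representation $\rho:G_S\to\GL_2(A)$, and
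\begin{equation}\label{eq:dense}
\text{every non-zero element of $A$ has non-zero image under all but finitely many $x_i$.}
\end{equation}
In the ordinary case, $\rho|_{G_{\Qp}}$ is upper triangular.

Next we choose a global class. The cohomology of $\rho\otimes A[[\Gamma]]$ is computed by a perfect complex over $A[[\Gamma]][1/p]$ that commutes with specialization. (Apply \cite[Proposition 1.6.5]{FK06} over $\QQ(\mu_q)$ and take $\Delta$-invariants.) Choose a non-zero $F\in pA[[\Gamma]]$ such that all its cohomology groups become free on inverting $F$.

For fixed $i$ and almost all $\chi$, the space $H^1(G_S,V_i\otimes\chi^{-1})$ is a line on which $\exp^*$ is injective. This follows from Theorem~\ref{thm:KR} and the Euler characteristic formula. Hence $H^1(G_S,\rho\otimes A[[\Gamma]])[1/F]$ has rank one. Choose a generator $z\in H^1(G_S,\rho\otimes A[[\Gamma]])$. Whenever $x_i(F)(\chi)\ne0$, the class $z_{x_i,\chi}$ spans $H^1(G_S,V_i\otimes\chi^{-1})$, so that
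\begin{equation}\label{eq:criterion}
H^1_f(\QQ,V_i\otimes\chi^{-1})\ne0\iff\exp^*(z_{x_i,\chi})=0 .
\end{equation}
Fix an index $i_0$ with $x_{i_0}(F)\ne0$.

We claim that there are a non-zero $G\in\cA^\dagger(\Gamma)$ and a finite group $\Xi$ of characters of $\Gamma$ with the following property: if the conductor of $\chi$ exceeds a fixed multiple of $e_{L_i}$, then
\begin{equation}\label{eq:G}
\exp^*(z_{x_i,\chi\xi})=0\ \text{ for all }\xi\in\Xi\quad\Longrightarrow\quad x_i(G)(\chi)=0 .
\end{equation}

In the ordinary case, let $D$ be attached to the quotient character of $\rho|_{G_{\Qp}}$, and let $\bar z\in D^{\psi=1}$ be the image of $z$. The specializations of $z$ and $\bar z$ have the same dual exponential. Let $G$ be the coordinate of $(1-\varphi)\bar z$ in a basis given by Proposition~\ref{prop:oc}(iii). By Lemma~\ref{lem:ell}, $x_i(G)(\chi)=0$ if and only if $\exp^*(z_{x_i,\chi})=0$. Taking $i=i_0$ shows that $G\ne0$, so the claim holds with $\Xi=\{1\}$.

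In the non-ordinary case, let $D$ be attached to $\rho|_{G_{\Qp}}$ and put $y=(1-\varphi)z$. A character is a linear combination of $\Zp$-valued functions. So Lemma~\ref{lem:indep}, applied at $x_{i_0}$, gives a $\Delta$-invariant function $\alpha:(\ZZ/p^m)^\times\to\Zp$ such that
\[
G:=\det(y,m_\alpha y)\ne0,
\]
the determinant being taken in a basis of $(D^\dagger)^{\psi=0,\Delta}$. Let $\Xi$ consist of the characters of $\Gamma$ of conductor dividing $p^m$. Under the hypothesis of \eqref{eq:G}, parts (iii) and (iv) of Lemma~\ref{lem:ell} give $\ell_\chi(m_\xi y)=0$ for all $\xi\in\Xi$. Hence $\ell_\chi(y)=\ell_\chi(m_\alpha y)=0$. By parts (i) and (ii), the coordinate vectors of $y$ and $m_\alpha y$, evaluated at $(x_i,\chi)$, lie in the kernel of a non-zero linear form. Their determinant thus vanishes, which proves the claim.

Let $B$ be a constant given by Lemma~\ref{lem:zeros} for both $F$ and $G$. Choose a finite group $\Xi'\supset\Xi$ of characters of $\Gamma$ with $\#\Xi'>B(\#\Xi+1)$. Since $[L_i:\Qp]\ll p^{a_i}$ and $j_i-a_i\to\infty$, the following hold for large $i$:
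\begin{itemize}
\item $x_i(F)$ and $x_i(G)$ are non-zero, by \eqref{eq:dense};
\item the characters in $\chi_i\Xi'$ lie in the annulus of Lemma~\ref{lem:zeros} and in the range of \eqref{eq:G};
\item they are all conjugate to $\chi_i$ over $L_i$, so their Selmer groups are all non-zero.
\end{itemize}
By \eqref{eq:criterion} and \eqref{eq:G}, $x_i(G)$ vanishes at all but at most $B\cdot\#\Xi$ of these characters. It therefore has more than $B$ zeros in the annulus, a contradiction.
\end{proof}

\section{Points of low degree on $X(p^n)$ over the cyclotomic tower}
For a lattice $T$ in a $\Qp$-plane, write $M_T=\End(T)$ and $\GL_T(p^a)=1+p^aM_T$. For an elliptic curve $E$ over a number field $F$, let $\rho_E$ be the representation of $G_F$ on $T_pE$. From now on, implied constants depend only on $p$.

\begin{theorem}\label{thm:low}
Let $E$ be an elliptic curve without CM, defined over $\QQ(j(E))$. Put $T=T_pE$ and $\cG=\pm\rho_E(G_{\QQ(j(E))})$. Let $a\ge3$, and let $c$ be as in Theorem~\ref{thm:selmer}. Suppose that
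\begin{enumerate}[(a)]
\item $\det(\cG\cap\GL_T(p^a))\subset1+p^{a+c+1}\Zp$;
\item $\cG\cap\SL(T)\cap\GL_T(p^a)\subset\GL_T(p^{a+1})$.
\end{enumerate}
Then $[\cK(j(E),E[p^a]):\cK]\gg p^{3a}$.
\end{theorem}
\begin{proof}
Put $n=a+1$. Let $\mathbf X/\QQ$ be the compactified modular curve classifying elliptic curves with a basis of their $p^n$-torsion, and let $\mathbf J=\mathrm{Pic}^0(\mathbf X)$. The geometric components of $\mathbf X$ are copies of $X(p^n)$, so they have gonality $\gg p^{3n}$ by \cite{Abr96}.

Choose a point $y\in\mathbf X(\overline\QQ)$ above $j(E)$, and let $Z_0$ be the sum of its conjugates over $\cK$. We have $\deg Z_0\le p^3[\cK(j(E),E[p^a]):\cK]$. It is therefore enough to construct a non-zero principal divisor whose positive part has degree $\ll\deg Z_0$.

Let $N$ be the kernel of $\SL_2(\ZZ/p^n)\to\SL_2(\ZZ/p^a)$. Let $\sigma\in G_\QQ$ satisfy $\chi_\cyc(\sigma)=1+p^{a+c}$. Define
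\[
\theta=\left(\sm{1+p^a}00{1-p^a}-1\right)\sum_{s,t\in\ZZ/p}\sm1{p^as}{p^at}1\in\ZZ[N],\qquad Z=(\sigma-1)\theta Z_0 .
\]
If $\tau\in G_\QQ$ sends $y$ into $Ny$, then $\tau$ fixes $j(E)$ and one of $\pm\rho_E(\tau)$ lies in $\GL_T(p^a)$. So (a) and (b) imply that the divisors $hZ_0$ and $h\sigma Z_0$, for $h\in N$, have pairwise disjoint supports. In particular, $Z\ne0$.

We show that the class of $Z$ in $\mathbf J(\cK)$ is torsion. Let $\pi$ be a cuspidal automorphic representation contributing to $\theta V_p\mathbf J$. Then $\pi_p$ contains a character
\[
1+p^aY\longmapsto\zeta_1^{\tr(\xi Y)}
\]
of $1+p^aM_2(\Zp)$, where $\xi$ is diagonal with entries that are distinct modulo $p$. This is a split fundamental stratum. By \cite[\S14.2]{BH06}, $\pi_p$ is a principal series induced from two characters of conductor dividing $p^n$, whose ratio has conductor exactly $p^n$.

Hence $\theta V_p\mathbf J\otimes\overline{\QQ}_p$ is a sum of representations $V_g\otimes\chi'$, with $g\in\cF_n$ and $\chi'$ of conductor dividing $p^n$. Every character $\chi$ of $\Gal(\cK/\QQ)$ with $\chi(\sigma)\ne1$ has conductor at least $p^{n+c}$. By Theorem~\ref{thm:selmer} and Kummer theory, $\sigma$ acts trivially on $\theta\mathbf J(\cK)\otimes\QQ$. This space contains the class of $\theta Z_0$, so the class of $Z$ is torsion.

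Fix a prime $\ell\in\{3,5\}$ different from $p$. Let $\sigma_\ell\in G_\QQ$ be a Frobenius element at a place above $\ell$, and put
\[
W=(T_\ell-\sigma_\ell-\ell\langle\ell\rangle\sigma_\ell^{-1})Z .
\]
By the Eichler--Shimura relation, $W$ reduces to zero at this place. Its class is a torsion point of $\mathbf J(\cK)$, and $\ell$ is odd and unramified in $\cK$. So $W$ is principal. Its positive part has degree at most $4(\ell+1)p^2\deg Z_0$.

It remains to see that $W\ne0$; compare \cite[Proposition 2.2]{DS25}. The $\ell$-isogeny graph of non-CM $j$-invariants is a union of $(\ell+1)$-regular trees. Let $\Sigma$ be the finite set of conjugates of $j(E)$. Some element of $\Sigma$ has a neighbour that is neither in $\Sigma$ nor adjacent to another element of $\Sigma$. As $G_\QQ$ is transitive on $\Sigma$, every element has such a neighbour. Take $j_1\in\Sigma$ below the support of $Z$, and such a neighbour $j_2$ of $j_1$. The correspondence $T_\ell$ induces a bijection between the fibres of $\mathbf X$ over $j_1$ and $j_2$. So $W$ is non-zero above $j_2$.
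\end{proof}

\section{The degrees of $p$-power torsion points}

\begin{theorem}\label{thm:main}
For every prime $p$, there is a constant $c_p>0$ such that, if an elliptic curve $E$ over a number field $K$ has a $K$-rational point of order $p^n$, then
\[
[K:\QQ]\ge c_p\,p^n\,[\QQ(j(E)):\QQ]^{1/11}.
\]
\end{theorem}

We need a standard consequence of ramification at $p$.

\begin{lemma}\label{lem:ram}
If $E$ is defined over a number field $F$ and $G_F$ acts on $E[p^t]$ by scalars, then $[F:\QQ]\gg p^t$.
\end{lemma}
\begin{proof}
After an extension of bounded degree, $E$ is semistable. Fix a place above $p$, with ramification index $e$. If the reduction is multiplicative or ordinary, then inertia acts trivially on a cyclic quotient of $E[p^t]$ of order $p^t$. It then acts trivially on $E[p^t]$ and on $\mu_{p^t}$, so $e\ge p^{t-1}$.

Suppose that the reduction is supersingular, and let $h$ be the truncated valuation of the Hasse invariant. By the theory of the canonical subgroup \cite[Theorem 3.10.7]{Kat73}, one $p$-isogeny leads to a curve with $0<h<p/(p+1)$, and each further quotient by a non-canonical subgroup divides $h$ by $p$. Every subgroup of $E[p^t]$ is rational. So we reach a curve over $F$ with $0<h\le p^{1-t}$, and again $e\ge p^{t-1}$.
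\end{proof}

\begin{proposition}\label{prop:jfield}
Let $E$ be an elliptic curve without CM, defined over $\QQ(j(E))$. Suppose that the group $\pm\rho_E(G_{\QQ(j(E))})\cap\GL_{T_pE}(q)$ fixes a point of order $p^k$. Then $[\QQ(j(E)):\QQ]\gg p^{11k/10}$.
\end{proposition}
\begin{proof}
We write $f\lesssim g$ for $f\le g+O(1)$.

\smallskip\noindent\emph{Step 1: the Lie algebra.}
The $j$-invariants of the curves $p$-power isogenous to $E$ are the vertices of the tree of lattices in $V_pE$. The stabilizer of this tree in $G_\QQ$ has finite orbits, so it stabilizes a vertex or an edge. Let $E_0$ correspond to this vertex, or to an end of this edge. An element fixing some vertex cannot reverse the edge. Hence $F=\QQ(j(E_0))$ is contained in $\QQ(j)$ for every vertex $j$.

Choose a model of $E_0$ over $F$, and put $T_0=T_pE_0$ and $\cG=\pm\rho_{E_0}(G_F)$. The group attached to a vertex in Theorem~\ref{thm:low} is then the stabilizer in $\cG$ of the corresponding lattice. Write $T_E=T_pE$. We have
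\[
[\QQ(j(E)):\QQ]=p^{\delta+\iota},\qquad\text{where}\quad p^\delta=[F:\QQ],\quad p^\iota=[\cG:\operatorname{Stab}_\cG T_E].
\]

The group $\cG\cap\GL_{T_0}(p^3)$ is a torsion-free pro-$p$ group of rank at most $4$. By \cite[Theorems 3.10 and 4.5, Corollary 7.14]{DDMS99}, it has a uniform characteristic subgroup $\cG_0$ of bounded index, and $\fg=\log\cG_0\subset p^3M_{T_0}$ is a Lie algebra over $\Zp$. It has rank $4$ by \cite{Ser68}. Put $m=[\cG:\cG_0]\ll1$.

Let $\mathbf e\in T_E$ lift the given point of order $p^k$. If $Y\in\fg\cap M_{T_E}$, then $\exp(qY)$ fixes $\mathbf e$ modulo $p^k$. Therefore
\begin{equation}\label{eq:kills}
qY\mathbf e\in p^kT_E\qquad(Y\in\fg\cap M_{T_E}).
\end{equation}
For any $Y\in\fg$, there is an $s\lesssim\iota$ such that $\exp(p^sY)\in\GL_{T_E}(q)$. Applying \eqref{eq:kills} to $p^sY$ and taking determinants, we get
\begin{equation}\label{eq:iota}
\iota\gtrsim\tfrac12\left(k-v(\det Y)\right)\qquad(Y\in\fg).
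\end{equation}

Let $\fg^1\subset\fg$ be the subalgebra of trace zero. Write $\fg=\Zp\eta\oplus\fg^1$ and $\eta=\lambda+h$, with $\lambda$ scalar and $\tr h=0$. Put $e=v(\lambda)$. Then $[F\cap\cK:\QQ]\asymp p^e$, because $\det\rho_{E_0}=\chi_\cyc$.

Let $b$ be the largest integer such that $\det(\fg^1)\subset p^{2b}\Zp$, and choose $x\in\fg^1$ with $v(\det x)\le2b+1$. For $Y,Y'\in p^{-b}\fg^1$, both $Y^2$ and $YY'+Y'Y$ lie in $\Zp$. So $p^{-b}\fg^1$ generates an order, and there is a lattice $T$ with $\fg^1\subset p^bM_T$. Let $t$ be the largest integer such that $t\le b$ and $h\in p^tM_T$. Finally, put
\[
u=\min(b,\,b+e-t).
\]

\smallskip\noindent\emph{Step 2: two lower bounds for $\delta$.}
We claim that
\begin{equation}\label{eq:delta}
\delta\gtrsim\max(t,\,e+3u).
\end{equation}
If $t\ge2$, then $\cG_0$ stabilizes $T$ and acts on $T/p^tT$ by scalars. So Lemma~\ref{lem:ram} gives $\delta\gtrsim t$.

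For the second bound, let $C$ be a large constant and put
\[
l=\max(0,\,t-e+2C),\qquad a=b-l-C .
\]
Then $u-3C\le a\le b+e-t-3C$. We may assume that $a\ge3$, since $\delta\gtrsim e$. Given a basis $e_1,e_2$ of $T$, write $Y_{21}$ for the lower left entry of $Y$. If $t<b$, choose the basis so that $v(h_{21})\le t+1$; this is possible because $p^{-t}h$ has trace zero and is non-zero modulo $p$. If $t=b$, choose any basis.

Let $T'=\Zp e_1+\Zp p^le_2$. Then $\fg^1\subset p^{b-l}M_{T'}=p^{a+C}M_{T'}$. Suppose that $Y=s\eta+Y^1\in\fg\cap p^aM_{T'}$, with $Y^1\in\fg^1$. Then $v(Y_{21})\ge a+l=b-C$, and hence $v(s)\ge b-t-C-1$. (If $t=b$, this is trivial.) It follows that $v(\tr Y)\ge a+2C-1$.

If $g\in\cG\cap\GL_{T'}(p^a)$, then $m\log g\in\fg\cap p^aM_{T'}$. So for $C$ large enough, the curve corresponding to $T'$ satisfies (a) and (b) of Theorem~\ref{thm:low}. As $\cG_0\cap\SL(T')=\exp\fg^1$ acts trivially on $T'/p^aT'$, that theorem gives $[F\cK:\cK]\gg p^{3a}$. In other words, $\delta-e\gtrsim3u$, which proves \eqref{eq:delta}.

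\smallskip\noindent\emph{Step 3: the case $t\le e+1$.}
We have
\[
[x,[x,\eta]]=2\tr(x^2)h-2\tr(xh)x,\qquad\tr(xh)=\tr(x\eta)\in\Zp .
\]
So $\fg$ contains $2\tr(x^2)h$, and hence the scalar $2\tr(x^2)\lambda$. By \eqref{eq:kills}, $k\lesssim e+2b$. We also have $u\ge b-1$. Now \eqref{eq:delta}, together with \eqref{eq:iota} for $Y=x$, gives
\[
\delta+\iota\gtrsim(e+3b)+(k/2-b)\gtrsim3k/2 .
\]

\smallskip\noindent\emph{Step 4: the case $t\ge e+2$.}
Here $u=b+e-t\ge e$ and $v(\det\eta)=2e$. We first show that $k\lesssim e+b$.

Choose a new basis of $T$ such that $T_E$ is homothetic to $\Zp e_1+\Zp p^{l'}e_2$, for some $l'\ge0$. Then the upper triangular elements of $M_T$ lie in $M_{T_E}$. Suppose that $Y\in\fg$ is upper triangular and lies in $\mu(1+pM_T)$, for some $\mu\in\Zp$. Then $Y$ is $\mu$ times a unit of $M_{T_E}$, so $k\lesssim v(\mu)$ by \eqref{eq:kills}. It thus suffices to find such a $Y$ with $v(\mu)\le e+b+1$.

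If $\eta_{21}=sx_{21}$ for some $s\in\Zp$, take $Y=\eta-sx$ and $\mu=\lambda$. Otherwise, $x_{21}=s\eta_{21}$ for some $s\in\Zp$. If $v(s)+e<b$, take $Y=s\eta-x$ and $\mu=s\lambda$. If $v(s)+e\ge b$, then $x-sh$ is upper triangular, has trace zero, and is congruent to $x$ modulo $p^{b+2}M_T$. Its diagonal entries are therefore $\omega$ and $-\omega$, with $v(\omega)=b$. We have $[x,\eta]_{21}=[x-sh,h]_{21}=-2\omega\eta_{21}$ and $[x,\eta]\in p^{b+t}M_T$. So we may take $Y=2\omega\eta+[x,\eta]$ and $\mu=2\omega\lambda$.

Thus $k\lesssim e+b\le u+b$. Now \eqref{eq:delta}, together with \eqref{eq:iota} for $Y=\eta$, gives
\[
\delta+\iota\ \gtrsim\ \max(b-u,\,3u)+\frac k2\ \ge\ \frac35(b+u)+\frac k2\ \gtrsim\ \frac{11k}{10}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $j=j(E)$ and $d_j=[\QQ(j):\QQ]$. Let $E_1/\QQ(j)$ have invariant $j$, and put $T=T_pE_1$ and $\cG=\pm\rho_{E_1}(G_{\QQ(j)})$. The curves $E$ and $E_1$ become isomorphic over an extension of $K$ of degree at most $6$. So there is a primitive vector $\mathbf e\in T$ whose $\cG$-orbit modulo $p^n$ has at most $12[K:\QQ(j)]$ elements.

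Let $k\le n$ be the largest integer such that $\cG\cap\GL_T(q)$ fixes $\mathbf e$ modulo $p^k$. For $g\in\GL_T(q)$, the matrix $g^{p^i}-1$ is $p^i(g-1)$ times a unit commuting with $g$. Hence the orbit has at least $p^{n-k}$ elements, and
\[
[K:\QQ]\gg d_j\,p^{n-k}.
\]
If $E$ has no CM, then $p^k\ll d_j^{10/11}$ by Proposition~\ref{prop:jfield}. If $E$ has CM by an order $\cO$, then by \cite[Corollary 1.5]{BC20} the group $\cG$ contains a subgroup of $(\cO\otimes\Zp)^\times$ of index dividing $\#\cO^\times$. It therefore contains the scalar $(1+q)^{12}$, and $p^k\ll1$. The theorem follows in both cases.
\end{proof}

\begin{corollary}\label{cor:least}
The least degree of a non-cuspidal closed point of $X_1(p^n)_{/\QQ}$ is $\asymp_p p^n$. For every $C>0$ and all sufficiently large $n$, every non-cuspidal point of degree at most $Cp^n$ is a CM point.
\end{corollary}
\begin{proof}
The lower bound is Theorem~\ref{thm:main}. For the upper bound, fix a curve $E$ with CM by a maximal order in which $p=\mathfrak p\bar{\mathfrak p}$ splits. Over a fixed number field, the Galois group acts on the cyclic group $E[\mathfrak p^n]$ through $(\ZZ/p^n)^\times$. This gives a point of degree $\ll p^n$.

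If a non-cuspidal point has degree at most $Cp^n$, then its $j$-invariant has degree at most $(C/c_p)^{11}$, by Theorem~\ref{thm:main}. For non-CM curves with $j$-invariant of bounded degree, the $p$-adic Galois image has bounded index in $\GL_2(\Zp)$, by Cadoret and Tamagawa \cite[Theorem 1.1]{CT13}. A point of order $p^n$ on such a curve has degree $\gg_{p,C}p^{2n}$, which exceeds $Cp^n$ for large $n$.
\end{proof}

\begin{remark}
The constant in Theorem~\ref{thm:selmer} comes from an argument by contradiction. For this reason, we have no control over the dependence of $c_p$ on $p$, and we obtain nothing about points of large prime order. Note also that Theorem~\ref{thm:main} is sharp for the exponent of $E(K)[p^\infty]$. For the order of this group it gives $O_p([K:\QQ]^2)$, whereas a linear bound is expected.
\end{remark}

\end{document}
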